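\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bs}{\backslash}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sprod}[2]{\langle#1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
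\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Fourier coefficients of cusp forms and the dominance order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the even partitions which support a Fourier coefficient of a cuspidal representation of a symplectic or metaplectic group form a lower set in the dominance order. The same holds for odd partitions and orthogonal groups. A generic cuspidal representation of any of these groups has a non-zero Fourier coefficient for every partition which comes from a rational nilpotent orbit.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a number field with adele ring $\A$, and fix a non-trivial character $\psi$ of $F\bs\A$. For a group $H$ over $F$ write $[H]=H(F)\bs H(\A)$. Let $G$ be a connected semisimple group over $F$, with Lie algebra $\g$ and Killing form $\kappa$. A nilpotent element $f\in\g(F)$ is part of an $\mathfrak{sl}_2$-triple $(e,h,f)$, and $h$ defines a grading of $\g$. Put $N_f=\exp\g_{\ge2}$ and $\psi_f(\exp Y)=\psi(\kappa(f,Y))$. We say that a $G(\A)$-invariant space of smooth functions on $[G]$ \emph{supports} $f$ if the Fourier coefficient
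\[
\varphi\mapsto\int_{[N_f]}\varphi(n)\psi_f(n)^{-1}\ dn
\]
is not identically zero on it. This is a property of the $G(F)$-orbit of $f$. A cuspidal representation $\pi$ is generic precisely when it supports a regular nilpotent element.

Much is known about the \emph{maximal} orbits supported by $\pi$, thanks to Ginzburg--Rallis--Soudry, Jiang--Liu--Savin, Gomez--Gourevitch--Sahi and others \cite{GRS03, Gi, JL, JLS, GGS21}. To what extent do they determine the rest? That is, if $\pi$ supports an orbit, does it support the smaller ones?

For $\GL_n$ the answer is positive, by a theorem of Gomez--Gourevitch--Sahi \cite{GGS17}. Their method of deforming the grading makes sense for any group. However, it only leads to nilpotent elements which are centralized by a non-central split torus. This is enough for $\GL_n$, where every non-regular orbit meets a proper Levi subalgebra. The other classical groups have many distinguished orbits. As far as we know, the question has been open for them, even for generic $\pi$.

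Let $V$ be a non-degenerate symplectic or quadratic space over $F$, of dimension at least $3$ in the quadratic case. Let $G$ be $\Sp(V)$, its metaplectic double cover $\Mp(V)$, or $\SO(V)$. We say that $\pi$ supports a partition of $\dim V$ if it supports some $f$ of that Jordan type. An integer has \emph{good parity} if it is even in the symplectic and metaplectic cases, and odd in the orthogonal case. A partition has good parity if all its parts do. The partitions of distinguished orbits have good parity, and so do the maximal partitions supported by a cuspidal representation \cite{GGS21}.

\begin{theorem} \label{thm: main}
Let $\pi$ be a cuspidal automorphic representation of $\Sp(V)$, $\Mp(V)$ or $\SO(V)$.
\begin{enumerate}
\item If $\pi$ supports a partition $p$ of good parity, then it supports every partition of good parity which is dominated by $p$.
\item If $\pi$ is generic, then every geometric nilpotent orbit which meets $\g(F)$ contains an element supported by $\pi$.
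\end{enumerate}
\end{theorem}

The proof also gives rational information. A \emph{block} is a non-degenerate space $V_1$, of dimension $a$ say, together with a skew-adjoint nilpotent operator $f_1$ which has a cyclic vector $v$. Then $a$ has good parity, and the block is determined up to isomorphism by its \emph{type} $(a,d)$, where
\[
d=\sprod{f_1^kv}{f_1^{a-1-k}v}\in F^*/(F^*)^2,\qquad k=\lfloor a/2\rfloor.
\]
A nilpotent element whose partition has good parity is an orthogonal sum of blocks. Let $\cS([G])$ be the space of smooth functions on $[G]$ which are rapidly decreasing together with all their derivatives. It contains the cusp forms.

\begin{theorem} \label{thm: rational}
Let $G$ be as in Theorem \ref{thm: main} and let $\cV\subset\cS([G])$ be an invariant subspace. Suppose that $\cV$ supports the orthogonal sum of blocks of types $(a_1,d_1),\dots,(a_r,d_r)$, $a_1\ge\dots\ge a_r$, and of the zero operator on a space of dimension at most one. Let $b_1\ge\dots\ge b_r$ satisfy
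\[
b_1+\dots+b_j\le a_1+\dots+a_j,\qquad j=1,\dots,r.
\]
Then $\cV$ supports every element of $\g(F)$ which is the orthogonal sum of blocks of types $(b_1,d_1),\dots,(b_r,d_r)$ and of an arbitrary nilpotent operator with Jordan blocks of size at most $b_r$.
\end{theorem}

We use the Gelfand--Graev and Fourier--Jacobi descents of \cite{GRS11}. Usually one looks at the smallest group to which $\pi$ has a non-zero descent, since that descent is cuspidal. Here it is the other descents which matter. They are rapidly decreasing and have non-zero constant terms, so they have continuous spectrum. (For generic $\pi$ this is familiar from the Rankin--Selberg integrals described in \cite{GRS11}.) Eisenstein series have many Fourier coefficients, and the next result transfers them to the descent. It holds for all groups.

\begin{theorem} \label{thm: constant}
Let $G$ be any connected semisimple group over $F$, or a metaplectic group, and let $\cV\subset\cS([G])$ be an invariant subspace. Let $P$ be a parabolic $F$-subgroup, $R$ a unipotent $F$-subgroup, and $\chi$ a character of $R(\A)$ trivial on $R(F)$. Write $\varphi_P$ for the constant term of $\varphi$ along $P$. If
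\[
\int_{[R\cap P]}\varphi_P(r)\chi(r)^{-1}\ dr\ne0
\]
for some $\varphi\in\cV$, then $\int_{[R]}\varphi(r)\chi(r)^{-1}\ dr\ne0$ for some $\varphi\in\cV$.
\end{theorem}

Rapid decay is essential here, as the constant functions show. The proof rests on Langlands's spectral decomposition. Neither functoriality nor any property of $L$-functions is needed.

Several cases of the original question are not settled here. We do not treat unitary or exceptional groups. For non-generic $\pi$ we obtain only some of the partitions which are not of good parity. Finally, Theorem \ref{thm: rational} need not list all the rational orbits which are supported.

The paper is arranged as follows. In \S\ref{sec: unipotent} we phrase the usual manipulations of unipotent periods in terms of the orbit method. Theorem \ref{thm: constant} is proved in \S\ref{sec: constant}. In \S\ref{sec: classical} we combine it with descent to obtain Theorems \ref{thm: main} and \ref{thm: rational}. A few special cases are spelled out in \S\ref{sec: examples}.

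\section{Unipotent periods} \label{sec: unipotent}

In this section and the next, $G$ is as in Theorem \ref{thm: constant}. In the metaplectic case $G(\A)$ denotes the cover. We regard $\Sp(V)(F)$ and the adelic points of unipotent subgroups as subgroups of it through the canonical splittings. Orthogonal complements in $\g$ are taken with respect to $\kappa$. For now, $\cV$ is any invariant space of smooth functions on $[G]$.

\subsection{}
Let $R$ be a unipotent $F$-subgroup with Lie algebra $\fr$. By a theorem of Moore \cite{Mo}, $L^2([R])$ is the multiplicity free sum of the Kirillov representations $\pi_O$, where $O$ ranges over the $R(F)$-orbits in $\fr^*(F)$.

\begin{definition}
An element $X\in\g(F)$ \emph{occurs on $R$} (or on $\fr$) for $\cV$ if the closure of $\cV|_{[R]}$ in $L^2([R])$ contains $\pi_O$, where $O$ is the orbit of $\kappa(X,\cdot)|_{\fr}$.
\end{definition}

This depends only on $X$ modulo $\fr^\perp$. It is unchanged if $X$ and $R$ are conjugated by the same element of $G(F)$. If $X$ defines a character of $R(\A)$, it means that the corresponding period is non-zero on $\cV$. In particular, $\cV$ supports $f$ if and only if $f$ occurs on $N_f$.

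The following lemma takes the place of Fourier expansion and of the exchange of roots of \cite[Ch.~7]{GRS11}. We will often use it without comment.

\begin{lemma} \label{lem: restrict}
Let $R'\subset R$ be unipotent $F$-subgroups. If $X$ occurs on $R$ then it occurs on $R'$. If $X$ occurs on $R'$ then some element of $X+(\fr')^\perp(F)$ occurs on $R$.
\end{lemma}

\begin{proof}
Since $R'$ is subnormal, we may assume that it is normal. Fix an orbit $O'$ for $R'$. For an invariant space of smooth functions on $[R]$, consider the condition that its restriction to $[R']$ is orthogonal to $\pi_{O'}$. By smoothing, this amounts to orthogonality to a certain family of functions in $L^2([R])$. Hence it holds for $\cV|_{[R]}$ if and only if it holds for the smooth vectors of every $\pi_O$ in the closure.

It remains to show that the orbits $O'$ which appear in the restriction of $\pi_O$ make up the projection of $O$. They form a non-empty $R(F)$-stable set. If $O'$ appears, then at a finite place $w$ the representation $\pi_{O',w}$ is a quotient of $\pi_{O,w}$. By Kirillov theory, $O'$ lies in the $R(F_w)$-orbit of the projection of $O$. Torsors under unipotent groups are trivial, so $O'$ lies in the projection of $O$ itself. The latter is a single $R(F)$-orbit, and we are done.
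\end{proof}

\subsection{}
The next lemma and the deformation in its proof are due to Gomez--Gourevitch--Sahi \cite{GGS17, GGS21}.

\begin{lemma} \label{lem: degenerate}
Let $(e',h',f')$ and $(e'',z,f'')$ be commuting $\mathfrak{sl}_2$-triples in $\g(F)$. If $\cV$ supports $f'+f''$ then it supports $f'$.
\end{lemma}

\begin{proof}
For $0\le t\le1$ let $\fn_t$ be the sum of the joint eigenspaces of $h'$ and $z$ on which $h'+tz\ge2$. For any $t$ we have $\fn_{t'}\subset\fn_t$ when $t'$ is close to $t$. By assumption $f'+f''$ occurs on $\fn_1$. Since $f''\in\fn_t^\perp$ for $t<1$, the element $f'$ occurs on $\fn_t$ for $t$ slightly less than $1$.

Let $t$ be the infimum of the parameters with this property. It is enough to show that $f'$ occurs on $\fn_t$, since then $t=0$. By Lemma \ref{lem: restrict}, some $f'+Y$ occurs on $\fn_t$, where $Y$ has weight $-2$ for $h'+tz$ and positive weights for $z$. Let $\fr$ be the sum of the eigenspaces with $h'+tz=0$ and $z>0$. It normalizes $\fn_t$. The $h'$-weights of any such $Y$ are at most $-2$, so $[\fr,f']$ is the space of all such $Y$. By induction on the $z$-weight, $f'+Y$ is conjugate to $f'$ under $\exp\fr(F)$.
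\end{proof}

\section{Constant terms of rapidly decreasing functions} \label{sec: constant}

In this section we prove Theorem \ref{thm: constant}. Write
\[
\ell(\xi)=\int_{[R]}\xi(r)\chi(r)^{-1}\ dr,\qquad
\ell_P(\xi)=\int_{[R\cap P]}\xi(r)\chi(r)^{-1}\ dr.
\]
We may replace $\cV$ by its closure in $\cS([G])$. Fix a minimal parabolic subgroup of $P=MU$ and a maximal compact subgroup $K$ of $G(\A)$ in good position. Let $\rho$ denote right translation, and let $\cH$ be the algebra of bi-$K$-finite functions in $C_c^\infty(G(\A))$. The $K$-finite vectors form a dense subspace $\cV_K$ of $\cV$, which is an $\cH$-module.

\subsection{Spectral components}
We recall what we need from \cite[Ch.~IV and VI]{MW}, which includes covering groups. Let $Q$ be a standard parabolic subgroup with Levi part $L$. As usual $L(\A)=L(\A)^1\times A_L$ and $\fa_Q=\Lie A_L$. For an infinitesimal character $\nu$ of $L(F_\infty)$, let $\cA_{Q,\nu}$ be the space of square-integrable automorphic forms on $A_LL(F)\bs L(\A)$ with infinitesimal character $\nu$. It is admissible and semisimple, and it is non-zero for only countably many $\nu$.

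For a submodule $\cB\subset\cA_{Q,\nu}$ and $\lambda\in\fa_{Q,\C}^*$ we have the induced $\cH$-module $I(\cB,\lambda)$. It is realized on a space $I(\cB)$ which does not depend on $\lambda$. Let $E(\Phi,\lambda)$ be the Eisenstein series of $\Phi\in I(\cA_{Q,\nu})$. For $K$-finite $\varphi\in\cS([G])$ define $\hat\varphi(\lambda)\in I(\cA_{Q,\nu})$ and $\varphi_{Q,\nu,\lambda}$ by
\begin{equation} \label{eq: transform}
(\hat\varphi(\lambda),\Phi)=\int_{[G]}\varphi(g)\overline{E(g,\Phi,-\bar\lambda)}\ dg,\qquad
\varphi_{Q,\nu,\lambda}=E(\hat\varphi(\lambda),\lambda).
\end{equation}
Both are meromorphic in $\lambda$, regular on $i\fa_Q^*$, and $\cH$-equivariant in $\varphi$. By the functional equations, $\varphi_{Q,\nu,\lambda}$ does not change when $(L,\nu,\lambda)$ is conjugated by an element of the Weyl group of $G$ over $F$.

For a Borel set $B$ of infinitesimal characters of $G(F_\infty)$, let $p_B$ be the corresponding spectral projection of $L^2([G])$. It preserves every closed invariant subspace. Langlands's theorem gives the absolutely convergent expansion
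\begin{equation} \label{eq: plancherel}
(p_B\varphi,\varphi')=\sum_{Q,\nu}c_Q\int_{i\fa_Q^*}1_B(\nu+\lambda)\,(\varphi_{Q,\nu,\lambda},\varphi')\ d\lambda
\end{equation}
for $K$-finite $\varphi,\varphi'\in\cS([G])$, with constants $c_Q>0$.

\begin{lemma} \label{lem: components}
If $\ell$ vanishes on $\cV$, then $\ell(\varphi_{Q,\nu,\lambda})=0$ identically in $\lambda$, for all $\varphi\in\cV_K$, $Q$ and $\nu$.
\end{lemma}

\begin{proof}
For $k\in\cH$ there is a $K$-finite function $\varphi_k\in C_c^\infty([G])$, a Poincar\'e series, such that $(\xi,\varphi_k)=\ell(\rho(k)\xi)$ for all continuous $\xi$. It is orthogonal to $\cV$, and hence to $p_B\varphi$ for all $B$. By \eqref{eq: plancherel}, the sum over $(Q,\nu)$ of the push-forwards of the measures
\[
c_Q\,\ell(\rho(k)\varphi_{Q,\nu,\lambda})\ d\lambda
\]
under $\lambda\mapsto\nu+\lambda$ is zero. We have to rule out cancellation.

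Each of these maps is an affine embedding followed by the quotient by the Weyl group $W_\infty$ of the complexified Lie algebra of $G(F_\infty)$. So the push-forwards for $(Q,\nu)$ and $(Q',\nu')$ are mutually singular unless some $w\in W_\infty$ carries $\nu+i\fa_Q^*$ onto $\nu'+i\fa_{Q'}^*$. Moreover, outside a null set, two points of such subspaces have the same image only if they are related by an element $w$ of this kind.

Every component of such a $w$ induces the same map $\fa_Q\rightarrow\fa_{Q'}$. Cocharacters defined over $F$ which are conjugate over $\bar F$ are conjugate over $F$. Hence this map is also induced by an element $w_0$ of the Weyl group over $F$. Then $w_0^{-1}w$ fixes $\fa_Q$ pointwise, so it belongs to the Weyl group of $L(F_\infty)$. Thus the two triples $(L,\nu,\lambda)$ and $(L',\nu',\lambda')$ are conjugate by $w_0$, and the functions $\ell(\rho(k)\varphi_{Q,\nu,\lambda})$ take the same value at them.

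It follows that $\ell(\rho(k)\varphi_{Q,\nu,\lambda})=0$ for almost all $\lambda\in i\fa_Q^*$, and therefore for all $\lambda$. Since $k$ is arbitrary, this proves the lemma.
\end{proof}

We also need the generic irreducibility of parabolic induction, in the following form.

\begin{lemma} \label{lem: generic}
For $\lambda$ outside a countable union of hypersurfaces in $\fa_{Q,\C}^*$, every submodule of $I(\cA_{Q,\nu},\lambda)$ is of the form $I(\cB,\lambda)$.
\end{lemma}

\begin{proof}
We use a standard local fact. Given countably many inequivalent irreducible unitary representations $\sigma_w$ of $L(F_w)$, the representations $I(\sigma_w,\lambda)$ are irreducible and inequivalent for almost all imaginary $\lambda$. (It follows from the geometric lemma \cite{BZ} in the $p$-adic case; for the archimedean case see \cite{SV}. The arguments are the same for the double cover.) Hence the same holds globally, for the isomorphism classes $\sigma$ of constituents of $\cA_{Q,\nu}$.

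For a finite set $\mathfrak{F}$ of $K$-types let $\cH^{\mathfrak{F}}$ and $I(\sigma)^{\mathfrak{F}}$ be the corresponding parts of $\cH$ and $I(\sigma)$. By Burnside's theorem, the $I(\sigma,\lambda)$ are irreducible and inequivalent if and only if
\[
\cH^{\mathfrak{F}}\rightarrow\bigoplus_\sigma\operatorname{End}(I(\sigma)^{\mathfrak{F}})
\]
is onto for all $\mathfrak{F}$. The target is finite-dimensional and the map is entire in $\lambda$. So surjectivity holds for all $\mathfrak{F}$ outside countably many hypersurfaces. For such $\lambda$ the submodules are as described.
\end{proof}

\subsection{}
For $Q\subset P$ let $E^P(\Phi,\lambda)$ be the partial Eisenstein series, in which the sum is over $Q(F)\bs P(F)$. Put $\varphi^P_{Q,\nu,\lambda}=E^P(\hat\varphi(\lambda),\lambda)$.

\begin{lemma} \label{lem: partial}
Suppose that $\ell_P(\varphi_P)\ne0$ for some $\varphi\in\cV$. Then there are $Q\subset P$, $\nu$ and $\varphi\in\cV_K$ for which the meromorphic function $\ell_P(\varphi^P_{Q,\nu,\lambda})$ is not identically zero.
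\end{lemma}

\begin{proof}
Assume the contrary. By $\cH$-equivariance, $\ell_P$ then vanishes on all translates of the functions $\varphi^P_{Q,\nu,\lambda}$. On left $U(\A)$-invariant functions, $\ell_P$ is given by a compactly supported measure on $M(F)\bs M(\A)^1$, which we denote by the same symbol.

Let $\varphi\in\cV_K$. For $a\in A_M$ the function $\xi^a(m)=\varphi_P(ma)$ on $M(F)\bs M(\A)^1$ is rapidly decreasing together with its derivatives. For $\mu\in i(\fa_Q^P)^*$ let $\xi^a_\mu$ be its component of type $(Q\cap M,\nu,\mu)$, defined as in \eqref{eq: transform}. Take $\lambda=\mu+\eta$, where $\eta\in\fa_{P,\C}^*$ and $-\operatorname{Re}\eta$ is sufficiently positive. Then $E(\Phi,-\bar\lambda)$ is the absolutely convergent sum of $E^P(\Phi,-\bar\lambda)$ over $P(F)\bs G(F)$. Unfolding \eqref{eq: transform} gives, for compatible measures,
\[
\varphi^P_{Q,\nu,\mu+\eta}(m)=\int_{A_M}\xi^a_\mu(m)\,a^{-\eta}\delta_P(a)^{-\frac12}\ da,\qquad m\in M(\A)^1.
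\]
Since the Mellin transform is injective, $\ell_P$ vanishes on all translates of $\xi^1_\mu$. This holds for all $Q$, $\nu$ and $\mu$. The analogue of \eqref{eq: plancherel} for $M(\A)^1$, applied to $\xi^1$ and to the Poincar\'e series of $\ell_P$, now gives $\ell_P(\xi^1)=0$. That is, $\ell_P(\varphi_P)=0$ on the dense subspace $\cV_K$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: constant}]
Suppose that $\ell$ vanishes on $\cV$, and take $Q$, $\nu$, $\varphi$ as in Lemma \ref{lem: partial}. Choose $\lambda$ in the domain of absolute convergence of the Eisenstein series. By avoiding countably many hypersurfaces we can arrange that all the transforms \eqref{eq: transform} are regular at $\lambda$, that Lemma \ref{lem: generic} applies, and that $\ell_P(\xi)\ne0$ for $\xi=\varphi^P_{Q,\nu,\lambda}$.

The image of $\cV_K$ in $I(\cA_{Q,\nu},\lambda)$ is a submodule, so it equals $I(\cB,\lambda)$ for some $\cB$. In particular it is stable under multiplication by any $K$-finite function $\beta$ on $P(\A)\bs G(\A)$. By Lemma \ref{lem: components},
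\[
0=\ell(E(\beta\hat\varphi(\lambda),\lambda))=\int_{[R]}\sum_{\gamma\in P(F)\bs G(F)}\beta(\gamma r)\xi(\gamma r)\chi(r)^{-1}\ dr.
\]
The right-hand side converges absolutely. As a function of $\beta$ it is therefore a finite complex measure on the compact space $P(\A)\bs G(\A)$, and this measure is zero.

Restrict it to the $R(\A)$-orbit of the base point, which is a Borel set. Torsors under $R\cap P$ are trivial, so a rational point lies in this orbit only if it lies in the $R(F)$-orbit. Hence the restriction is the measure on $(R\cap P)(\A)\bs R(\A)$ with density
\[
r\mapsto\chi(r)^{-1}\ell_P(\rho(r)\xi).
\]
This density is continuous and does not vanish at the identity. We have reached a contradiction.
\end{proof}

The last step is the usual unfolding of a Fourier coefficient of an Eisenstein series (cf.~\cite{Gi, Cai}).

\begin{corollary} \label{cor: borel}
Suppose that $G$ is split and that the constant term along a Borel subgroup is non-zero on the invariant space $\cV\subset\cS([G])$. Then $\cV$ supports every nilpotent $f\in\g(F)$.
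\end{corollary}

Indeed, there is a Borel subgroup defined over $F$ which meets $N_f$ trivially.

\section{Symplectic, metaplectic and orthogonal groups} \label{sec: classical}

From now on $G$ is $\Sp(V)$, $\Mp(V)$ or $\SO(V)$, and $\cV\subset\cS([G])$ is an invariant subspace. For a non-degenerate subspace $W\subset V$ we write $\g(W)\subset\g$ for the Lie algebra of its isometry group.

\subsection{Descent}
Let $(V_1,f_1)$ be a block of type $(a,d)$ in $V$, with $a\ge2$. By Witt's theorem it is unique up to $G(F)$-conjugacy. Let $h_1\in\g(V_1)$ be a neutral element for $f_1$, and let $U_1$ be the unipotent subgroup on whose Lie algebra $h_1$ is positive. Put $V'=V_1^\perp$, and let $G'$ be the group attached to $V'$.

In the orthogonal case $f_1$ defines a character $\theta$ of $U_1(\A)$, which we extend trivially to $G'(\A)$. In the symplectic case its Kirillov representation factors through the Heisenberg group of $V'$, and we let $\theta$ range over the corresponding theta functions on $U_1(\A)\rtimes\Mp(V')(\A)$. The \emph{descent} $\cD_{a,d}\cV$ is the span of the functions
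\[
g\mapsto\int_{[U_1]}\varphi(ug)\overline{\theta(ug)}\ du,\qquad\varphi\in\cV,
\]
on $[G']$ \cite[Ch.~3]{GRS11}. In the symplectic case we take $G'=\Mp(V')$ and allow both genuine and non-genuine functions.

The descent is an invariant space, and it is contained in $\cS([G'])$ when $G'$ is semisimple.\footnote{If $g$ is far out in a Siegel set of $G'$, then $g^{-1}$ contracts some rational vector $x\in V'$ by a power of $\lVert g\rVert$. The exterior product of $x$ with a basis of the positive part of $V_1$ is fixed by $U_1$, so $(ug)^{-1}$ contracts it as well.} The remaining case is that of a quadratic space $V'$ of dimension two. There the only nilpotent element is $0$, and we will only need to know that the descent is non-zero.

For a unipotent $F$-subgroup $R\subset G'$ and a rational $X\in\g(V')$ we have
\begin{equation} \label{eq: descent}
X\text{ occurs on }R\text{ for }\cD_{a,d}\cV\iff f_1+X\text{ occurs on }U_1R\text{ for }\cV.
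\end{equation}
Indeed, the part of $L^2([U_1R])$ which lies over $f_1$ is the tensor product of the space of the functions $\theta$ with $L^2([R])$. Tensoring with the former takes the Kirillov representation of $X$ to that of $f_1+X$. In the symplectic case this is seen by using an $R$-stable Lagrangian subspace of $V'$.

\subsection{}
The next lemma compares the Fourier coefficients of $\cV$ with those of its descent. In the symplectic case it goes back to \cite{GRS03} (see also \cite{JL}). We give a proof which covers all cases.

\begin{lemma} \label{lem: stages}
Let $f_2\in\g(V')$ be a rational nilpotent element and let $f=f_1+f_2$.
\begin{enumerate}
\item Suppose that the Jordan blocks of $f_2$ have size at most $a$. If $\cD_{a,d}\cV$ supports $f_2$ then $\cV$ supports $f$.
\item Suppose that the partition of $f_2$ has good parity. If $\cV$ supports $f$ then $\cD_{a,d}\cV$ supports $f_2$.
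\end{enumerate}
\end{lemma}

\begin{proof}
Let $h_2\in\g(V')$ be a neutral element for $f_2$. Write $\g=\g(V_1)\oplus\g(V')\oplus\fm$ with $\fm\simeq V_1\otimes V'$, so that $[\fm,\fm]\subset\g(V_1)\oplus\g(V')$. Let $\fm_{i,j}$ be the part of $\fm$ of weight $(i,j)$ for $(h_1,h_2)$. It vanishes unless $|i|\le a-1$ and $i\equiv a-1\pmod2$. Put $\fn=\g(V_1)_{\ge2}\oplus\g(V')_{\ge2}$. For $-1\le c\le a-1$ with $c\equiv a-1\pmod 2$ set
\[
\fu_c=\fn\oplus\bigoplus_{i\ge c+2}\fm_{i,j}\oplus\bigoplus_{|i|\le c,\ i+j\ge2}\fm_{i,j}.
\]
For $c\ge0$ let $\fu_c'$ be obtained from $\fu_c$ by omitting the $\fm_{i,j}$ with $i=-c$.

Suppose that $\fm_{i,j}$ and $\fm_{i',j'}$ are summands of $\fu_c$. If $j+j'=0$ then $i+i'\ge2$, and if $i+i'=0$ then $j+j'\ge4$. Hence $\fu_c$ and $\fu_c'$ are subalgebras. They are unipotent, since $\fu_c$ is a sum of joint eigenspaces of $(h_1,h_2)$ in $\g$ whose weights are non-zero and include no opposite pair. We have $\fu_c'\subset\fu_{c-2}$ for $c\ge1$, and $\fu_{a-1}=\Lie N_f$. The Lie algebra of $U_1N_{f_2}$ is $\fu_{-1}$ if $a$ is even and $\fu_0'$ if $a$ is odd.

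By \eqref{eq: descent}, for the first part it suffices to show that if $f$ occurs on $\fu'_c$ then it occurs on $\fu_c$. Some $f+Y$ occurs on $\fu_c$, with $Y\in\bigoplus_{j\ge c+2}\fm_{c,-j}$. If $c=a-1$ then $Y=0$ by the assumption on $f_2$. Otherwise we can write $Y=[Z,f_1]$ with $Z\in\bigoplus_j\fm_{c+2,-j}\subset\fu_c$. The $h_1$-weights of $\Ad(\exp Z)f-f-Y$ are at least $c+2$, while those of $\fu_c$ are at least $-c$. Thus $f+Y\equiv\Ad(\exp Z)f$ modulo $\fu_c^\perp$, and $f$ occurs on $\fu_c$.

For the second part it suffices to show that if $c\ge1$ and $f$ occurs on $\fu'_c$ then it occurs on $\fu_{c-2}$. Now $\fm_{i,j}=0$ unless $i+j$ is even. So some $f+Y$ occurs on $\fu_{c-2}$, with $Y\in\bigoplus_{j\ge c}\fm_{-c,j}$. Write $Y=[Z,f_1]$ with $Z\in\bigoplus_{j\ge c}\fm_{2-c,j}\subset\fu_{c-2}$. We claim that
\[
\Delta=\Ad(\exp Z)f-f-Y=[Z,f_2]+\tfrac12[Z,Y]+\tfrac12[Z,[Z,f_2]]+\cdots
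\]
lies in $\fu_{c-2}^\perp$, which will finish the proof.

If $c=1$ then $\Delta\in\Lie U_1+\g(V')_{>0}$ and the claim is clear. Let $c\ge2$. The elements $[Z,Y]$ and $[Z,[Z,f_2]]$ of $\g(V_1)\oplus\g(V')$ have positive $h_2$-weights, and their $h_1$-weights are $2-2c$ and $4-2c$. So the first vanishes, and the second vanishes unless $c=2$. In either case $\Delta$ has $h_1$-weight $2-c$ and non-negative weights for $h_1+h_2$. On the part of $\fu_{c-2}$ of $h_1$-weight $c-2$, the weights of $h_1+h_2$ are at least $2$. The claim follows.
\end{proof}

\subsection{}
Next we show that shortening the block produces a constant term. This is one direction of the tower property of descent \cite[Ch.~7]{GRS11}, and it does not require cuspidality.

Suppose that $b=a-2m\ge2$. The orthogonal complement of a block of type $(b,d)$ is the sum of $V'$ and $m$ hyperbolic planes. Let $P_m$ be the stabilizer, in the corresponding group, of a complete flag in a maximal isotropic subspace of these planes. Its Levi part is $\GL_1^m\times G'$. Denote its unipotent radical by $U_{P_m}$.

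\begin{lemma} \label{lem: tower}
If $\cD_{a,d}\cV$ supports $f_2\in\g(V')$, then $f_2$ occurs on $U_{P_m}N_{f_2}$ for $\cD_{b,d}\cV$. In other words, the $f_2$-th Fourier coefficient of the constant term along $P_m$ is non-zero on $\cD_{b,d}\cV$.
\end{lemma}

\begin{proof}
Let $v_1\in V_1$ have highest weight for $h_1$, and put $v_i=f_1^{i-1}v_1$ and $k=\lfloor a/2\rfloor>m$. Then $\sprod{v_i}{v_j}=0$ unless $i+j=a+1$. An ordering $\omega$ of $v_1,\dots,v_k$ defines an isotropic flag. Let $U_\omega$ be the unipotent radical of its stabilizer. For the natural ordering $U_\omega=U_1$, so by \eqref{eq: descent} the element $f=f_1+f_2$ occurs on $U_\omega N_{f_2}$.

We move $v_1$ to the end one step at a time. We then move $v_2$ until it is just before $v_1$, and continue in this way up to $v_m$. We claim that $f$ occurs on $U_\omega N_{f_2}$ after each step. A typical step moves $v_j$ past $v_i$, where $j<i\le k$, and results in
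\[
\omega=(v_{j+1},\dots,v_i,v_j,v_{i+1},\dots,v_k,v_{j-1},\dots,v_1).
\]

For $x,y\in V$ define $x\cdot y\in\g$ by $w\mapsto\sprod yw x-\epsilon\sprod xw y$, where $\epsilon=1$ in the orthogonal case and $\epsilon=-1$ otherwise. The old and the new group differ by one root subgroup. By Lemma \ref{lem: restrict}, some $f+Y$ occurs on $U_\omega N_{f_2}$, with $Y=t\,v_j\cdot v_{a+1-i}$ and $t\in F$. Put $Z=-t\,v_j\cdot v_{a-i}$. Then
\[
[Z,f]=Y+t\,v_{j+1}\cdot v_{a-i},\qquad [Z,Y]\in F\,v_j\cdot v_j.
\]
The elements $Z$, $v_{j+1}\cdot v_{a-i}$ and $v_j\cdot v_j$ all belong to $\Lie U_\omega$. Hence $\Ad(\exp Z)f\equiv f+Y$ modulo $\Lie U_\omega$, which is orthogonal to $\Lie(U_\omega N_{f_2})$. This proves the claim.

The final ordering is $\omega=(v_{m+1},\dots,v_k,v_m,\dots,v_1)$. Let $f_1^\flat$ be the compression of $f_1$ to the span of $v_{m+1},\dots,v_{a-m}$. It is a block of type $(b,d)$, and $f_1-f_1^\flat\in\Lie U_\omega$. The group $U_\omega$ contains $U_1^\flat U_{P_m}$, where $U_1^\flat$ is the group attached to $f_1^\flat$ and $P_m$ is defined by $v_m,\dots,v_1$. So $f_1^\flat+f_2$ occurs on $U_1^\flat U_{P_m}N_{f_2}$, and it remains to apply \eqref{eq: descent}.
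\end{proof}

\subsection{}
We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm: rational}]
We use induction on $r$. Let $f'$ be the element which we want $\cV$ to support. If $b_1=1$ then $f'=0$ and there is nothing to prove. So assume that $a_1\ge b_1\ge2$, and write $a_1=b_1+2m$. Let $f_2$ and $f_2'$ be obtained from the given element and from $f'$ by removing their first blocks. Put $\cV'=\cD_{b_1,d_1}\cV$. By the first part of Lemma \ref{lem: stages}, it is enough to show that $\cV'$ supports $f_2'$.

By the second part of Lemma \ref{lem: stages}, $\cD_{a_1,d_1}\cV$ supports $f_2$. By Lemma \ref{lem: tower}, the $f_2$-th Fourier coefficient of the constant term along $P_m$ is non-zero on $\cV'$. In particular $\cV'\ne0$. We may therefore assume that $f_2'\ne0$, so that $\cV'$ lives on a semisimple group.

If $r=1$ then the complement of the first block has dimension at most one. Hence this group is split and $P_m$ is a Borel subgroup. Corollary \ref{cor: borel} applies.

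Suppose that $r\ge2$. Using the $m$ hyperbolic planes, extend the block of type $(a_2,d_2)$ in $f_2$ at both ends to a block of type $(a_2+2m,d_2)$. We do this so that its $m$ lowest weight vectors define the flag of $P_m$. Let $f^\sharp$ be the resulting nilpotent element. Then $f^\sharp\in\Lie P_m$, its Levi component is $f_2$, and its neutral element lies in the Levi subalgebra and extends that of $f_2$. Therefore
\[
N_{f^\sharp}\cap P_m=N_{f_2}\ltimes(N_{f^\sharp}\cap U_{P_m}),
\]
and $\psi_{f^\sharp}$ is equal to $\psi_{f_2}$ on the first factor and trivial on the second. By Theorem \ref{thm: constant}, $\cV'$ supports $f^\sharp$. Finally,
\[
b_2+\dots+b_j\le(a_2+2m)+a_3+\dots+a_j,\qquad j=2,\dots,r.
\]
So $\cV'$ supports $f_2'$ by the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
We use the fact that for a split classical group every nilpotent orbit has a rational point.

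Suppose that $\pi$ supports a sum of blocks of types $(a_i,d_i)$, $i=1,\dots,r$. Let $(b_1,\dots,b_s)$ be a partition of good parity dominated by $(a_1,\dots,a_r)$. Then $s\ge r$, and $V$ is the sum of blocks of types $(b_i,d_i)$, $i\le r$, and of a hyperbolic space. On the latter there is a nilpotent element with partition $(b_{r+1},\dots,b_s)$. The first part now follows from Theorem \ref{thm: rational}.

Suppose that $\pi$ is generic. A regular nilpotent element is the sum of a single block, say of type $(a,d)$, and of zero on a space of dimension at most one. By Theorem \ref{thm: rational} with $r=1$,
\begin{equation} \label{eq: generic}
\text{$\pi$ supports every $f$ which contains a block of type $(b,d)$, with $b$ its largest part.}
\end{equation}

Let $f'\in\g(F)$ be nilpotent, with largest part $b$. If $b$ has good parity, then $V$ contains a block of type $(b,d)$ with split complement. So the geometric orbit of $f'$, which in this case is determined by its partition, contains an element as in \eqref{eq: generic}.

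Otherwise, the $\mathfrak{sl}_2$-module $V$ has an orthogonal summand $W\otimes S_b$, where $W$ is a symplectic plane and $S_b$ is irreducible of dimension $b$. Let $f''$ be a non-zero nilpotent element of $\mathfrak{sl}(W)$. On this summand $f'+f''$ is a sum of blocks of sizes $b+1$ and $b-1$ (the latter is absent if $b=1$), and $(f'+f'')^b=b(f')^{b-1}f''$. By scaling $f''$ we can therefore make the larger block have type $(b+1,d)$. Then $\pi$ supports $f'+f''$ by \eqref{eq: generic}, and so it supports $f'$ itself by Lemma \ref{lem: degenerate}.
\end{proof}

\section{Special cases} \label{sec: examples}

Let $V$ be symplectic of dimension $2n$, and let $\pi$ be a cuspidal representation of $\Sp(V)$ or $\Mp(V)$.

\subsection{The subregular orbit}
Suppose that $\pi$ is generic and supports the regular orbit of type $(2n,d)$, with $n\ge2$. Then it supports the sum of the blocks $(2n-2,d)$ and $(2,e)$ for \emph{every} $e\in F^*$. For $n\ge3$ these orbits are distinguished.

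\subsection{The Siegel parabolic}
If $f$ has partition $(2,\dots,2)$ then $N_f$ is the unipotent radical of a Siegel parabolic subgroup. The orbit of $f$ is given by the non-degenerate quadratic form $T=\sprod{f\cdot}{\cdot}$ on $V/\ker f$. By a theorem of Li \cite{Li}, some non-degenerate $T$ gives a non-zero Fourier coefficient of $\pi$. Theorem \ref{thm: rational} lets us prescribe it.

\begin{corollary} \label{cor: siegel}
Suppose that $\pi$ supports a sum of blocks of types $(a_1,d_1),\dots,(a_r,d_r)$. Then its $T$-th Fourier coefficient is non-zero for every non-degenerate $T$ of rank $n$ which contains the diagonal form $\langle d_1,\dots,d_r\rangle$.
\end{corollary}

If $\pi$ is generic the condition is that $T$ represents $d$. For $n\ge4$, by the Hasse--Minkowski theorem, this only excludes the forms which at some real place are definite with sign opposite to that of $d$. In particular, if $F$ is totally imaginary and $n\ge4$, then all non-degenerate Siegel coefficients of a generic cuspidal representation are non-zero.

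\subsection{A theta lift}
The requirement that the invariants $d_i$ be kept cannot be removed from Theorem \ref{thm: rational}. Let $n=2$ and let $W$ be a split ternary quadratic space, the sum of $\langle d_0\rangle$ and a hyperbolic plane. Take a cuspidal representation of $\SO(W)$ whose theta lift to the metaplectic group of rank one vanishes. Its theta lift $\pi$ to $\Mp(V)$ is cuspidal and generic \cite{Fu}. For a suitable normalization of the additive character, the $T$-th coefficient of $\pi$ vanishes unless $T$ embeds in $W$, that is, unless $T$ represents $d_0$. Comparing with Corollary \ref{cor: siegel} we see that $d=d_0$, and that in this case the corollary lists all the non-degenerate $T$ which occur.

\end{document}
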